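\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\usepackage[left=3.3cm,right=3.3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\rC}{\operatorname{C}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sB}{\mathscr B}
\newcommand{\sH}{\mathscr H}
\newcommand{\sT}{\mathscr T}

\begin{document}

\title[The duplicity conjecture]{The duplicity conjecture for free and hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Kuhn and Steger (2001) that every irreducible tempered representation of a free group is monotonous, duplicitous or odd. In other words, either the representation has a unique realization on the boundary, or it has exactly two perfect realizations and all the others are combinations of these. The proof works for every non-elementary hyperbolic group. As in Houdayer--Ioana's work on asymptotic freeness \cite{HI23}, we carry an identity about reduced words over to a limit by means of noncommutative $\rL^p$-estimates for the multipliers that read the two ends of a word. In our setting the relevant exponent is $p=1$, and the estimates lead to an F.\ and M.\ Riesz theorem for hyperbolic groups. As an application, every pure state on the reduced $\rC^*$-algebra of a non-elementary hyperbolic group has at most two pure extensions to the boundary crossed product.
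\end{abstract}

\keywords{Boundary representations; Duplicity conjecture; Free Hilbert transforms; Hyperbolic groups; Noncommutative $\rL^p$-spaces; Pure states}

\maketitle

\section{Introduction}

We begin with the language of boundary realizations, which is due to Kuhn and Steger \cite{KS01}.

\subsection*{Terminology}
Throughout, $\Gamma$ is a non-elementary hyperbolic group and $\partial\Gamma$ is its Gromov boundary. The main example is a free group of finite rank at least two. A unitary representation of $\Gamma$ is {\em tempered} if it extends to the reduced $\rC^*$-algebra $A=\rC^*_r(\Gamma)$.

A {\em boundary representation} $(\sigma,P,K)$ consists of a unitary representation $\sigma$ of $\Gamma$ and a unital $*$-representation $P$ of $\rC(\partial\Gamma)$ on a Hilbert space $K$ such that
$$\sigma(g)P(f)\sigma(g)^*=P(f(g^{-1}\,\cdot\,))\qquad(g\in\Gamma,\ f\in\rC(\partial\Gamma)).$$
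The action of $\Gamma$ on $\partial\Gamma$ is amenable (see \cite{Ad94} and \cite[Section 5.3]{BO08}). Hence these are the representations of the reduced crossed product $\rC(\partial\Gamma)\rtimes\Gamma$, and $\sigma$ is always tempered.

A {\em boundary realization} of a unitary representation $(\pi,H)$ is a boundary representation $(\sigma,P,K)$ together with an isometry $\iota:H\to K$ that intertwines $\pi$ and $\sigma$ and for which $P(\rC(\partial\Gamma))\iota H$ spans a dense subspace of $K$. It is {\em perfect} if $\iota$ is onto. Two realizations are {\em equivalent} if some unitary equivalence of the boundary representations carries one isometry to the other. We always count realizations up to equivalence.

\subsection*{Main results}
Every tempered representation has a boundary realization, and the regular representation has a great many. Kuhn and Steger observed that the known irreducible examples have very few. In \cite{KS01} they conjectured that an irreducible tempered representation of a free group always follows one of three patterns. This is known as the {\em duplicity conjecture} (see also \cite{HKS22,KSS23}). Our main result proves it and extends it to hyperbolic groups.

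\begin{letterthm}\label{thm-main}
Let $(\pi,H)$ be an irreducible tempered representation of $\Gamma$. Then exactly one of the following holds.
\begin{itemize}
\item[$(\rm i)$] {\em Monotony.} There is only one boundary realization of $\pi$, and it is perfect.
\item[$(\rm ii)$] {\em Duplicity.} There are exactly two perfect realizations $\iota_\pm:H\to K_\pm$. The remaining realizations are the maps $\sqrt s\,\iota_+\oplus\sqrt{1-s}\,\iota_-:H\to K_+\oplus K_-$ with $0<s<1$.
\item[$(\rm iii)$] {\em Oddity.} There is only one boundary realization $\iota:H\to K$, and it is not perfect.
\end{itemize}
In case $(\rm iii)$, the representation of $\Gamma$ on $K\ominus\iota H$ is irreducible, inequivalent to $\pi$, and again odd.
\end{letterthm}

All three cases occur for free groups \cite{KS01,KSS16,KSS23}. The simplest example of duplicity is $\ell^2(\Gamma/\langle a\rangle)$ for a free generator $a$: one can identify $\Gamma/\langle a\rangle$ with the orbit of either fixed point of $a$ in $\partial\Gamma$.

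To our knowledge, the strongest earlier results are the following. Kuhn, Saliani and Steger \cite{KSS16,KSS23} proved the conjecture for the multiplicative representations of \cite{KS04}, which are built from finite systems of matrices. Hebisch, Kuhn and Steger \cite{HKS22} proved duplicity and oddity theorems for free groups under a Hilbert--Schmidt hypothesis on the given realizations, called the finite trace condition. Their theorems also yield irreducibility, which is an assumption in the conjecture. Theorem \ref{thm-main} needs no information on how $\pi$ is constructed and no trace condition.

The method comes from the work of Houdayer and Ioana \cite{HI23} on ultraproducts of free products. They sort the terms of an element according to their first and last letters. For finite sums of words, freeness is then a formal identity, but $\rL^2$-estimates are too weak to pass it to the ultraproduct. Their idea is to use the $\rL^p$-bounds of Mei and Ricard \cite{MR17} for the first and last letter projections.

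We apply this idea to a different limit. A matrix coefficient of $\pi$ is a pointwise limit of elements of the group von Neumann algebra that are bounded in $\rL^1$ and concentrate on projections of vanishing trace. A boundary realization imposes an identity relating the first and last letter projections of such coefficients. To pass this identity to the limit we need an estimate at $p=1$, where the projections are unbounded. We derive a suitable weak type estimate from a version of the Cotlar identity on which \cite{MR17} is based.

To state the outcome, fix a word length $|\cdot|$ on $\Gamma$ and write $(g|h)=\frac12(|g|+|h|-|g^{-1}h|)$. Let $\sH$ be the space of continuous functions $f:\Gamma\cup\partial\Gamma\to\R$ for which there are $C,\alpha>0$ with
\begin{equation}\label{eq-holder}
|f(g)-f(h)|\leq C\exp(-\alpha(g|h))\qquad(g,h\in\Gamma).
\end{equation}
For $f\in\sH$ and $y:\Gamma\to\C$, put
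$$(L_fy)(g)=f(g)y(g)\quad\text{and}\quad(R_fy)(g)=f(g^{-1})y(g).$$
When $\Gamma$ is free and $f$ is the indicator function of the words with a given first letter, these are first and last letter projections. For vectors $\xi,\eta$ in a unitary representation $\sigma$, write $[\xi,\eta](g)=\langle\xi,\sigma(g)\eta\rangle$. In a boundary representation we abbreviate $P(f|_{\partial\Gamma})$ to $P(f)$ and set
$$\Delta_f(\xi,\eta)=[P(f)\xi,\eta]-L_f[\xi,\eta],\qquad\Delta'_f(\xi,\eta)=[\xi,P(f)\eta]-R_f[\xi,\eta].$$
Let $\sB=A^*$ be the Banach space of coefficients of tempered representations. The group ring $\C\Gamma$ acts on functions on $\Gamma$ by left and right convolution.

\begin{letterthm}\label{thm-riesz}
For all $f_1,\dots,f_N\in\sH$ there is $C>0$ with the following property. Let $\varepsilon>0$. For $1\leq k\leq N$, let $\xi_k,\eta_k$ be vectors in a boundary representation with $\|\xi_k\|\|\eta_k\|\leq\varepsilon$, let $y_k$ be either $\Delta_{f_k}(\xi_k,\eta_k)$ or $\Delta'_{f_k}(\xi_k,\eta_k)$, and let $a_k,b_k\in\C\Gamma$ be contractions in $A$.

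If $\psi\in\sB$ and $\psi-\sum_ka_ky_kb_k\in\ell^2(\Gamma)$, then the distance in $\sB$ from $\psi$ to $\ell^2(\Gamma)$ is at most $C\varepsilon$.
\end{letterthm}

This distance is the norm of the singular part of $\psi$. The analogous statement for $\mathbb Z$ follows from the theorem of F.\ and M.\ Riesz, by which the positive Fourier coefficients of a measure on the circle determine its singular part. It is essential for us that $C$ does not depend on $a_k$ and $b_k$. This allows us to choose these elements by Kaplansky's density theorem.

\subsection*{Application to the extension of pure states}
The state extensions of a pure state of $A$ are governed by the boundary realizations of its GNS representation. Theorem \ref{thm-main} thus solves the pure state extension problem for the inclusion $A\subset\rC(\partial\Gamma)\rtimes\Gamma$.

\begin{letterthm}\label{thm-states}
Every pure state on $\rC^*_r(\Gamma)$ has at most two pure extensions to $\rC(\partial\Gamma)\rtimes\Gamma$, and every state extension is a convex combination of them.
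\end{letterthm}

The example $\ell^2(\Gamma/\langle a\rangle)$ shows that the bound is attained.

\subsection*{Application to the decomposition of boundary representations}
An irreducible boundary representation may become reducible when restricted to $\Gamma$. Our last result limits how this can happen.

\begin{letterthm}\label{thm-restriction}
Let $(\sigma,P,K)$ be an irreducible boundary representation. If $\sigma$ has an irreducible subrepresentation, then $\sigma$ is irreducible or is the sum of two inequivalent irreducible representations.

Moreover, an irreducible representation of $\Gamma$ is contained in at most two inequivalent irreducible boundary representations. If there are two, both are irreducible under $\Gamma$.
\end{letterthm}

This applies to the Koopman representation on $\rL^2(\partial\Gamma,\nu)$ for every ergodic quasi-invariant measure $\nu$. For Patterson--Sullivan measures, irreducibility is known by work of Bader--Muchnik \cite{BM11} and Garncarek \cite{Ga14}. For general $\nu$ the hypothesis on $\sigma$ cannot be omitted, since a free orbit in $\partial\Gamma$ gives the regular representation.

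\section{Preliminaries}

Inner products are linear in the first variable, and $e$ is the identity of $\Gamma$. The letter $C$ denotes a constant that may change from line to line. It depends only on $\Gamma$ and on the finite list of functions in $\sH$ under consideration. For such a list we use a common exponent $\alpha$ in \eqref{eq-holder}.

\subsection{Noncommutative $\rL^p$-spaces}
Let $M=\rL(\Gamma)$, with its canonical trace $\tau$. We identify $\rL^2(M)$ with $\ell^2(\Gamma)$. Products are convolutions, $y^*(g)=\overline{y(g^{-1})}$, and $\|y\|_p=\tau(|y|^p)^{1/p}$. The operator norm is $\|y\|_\infty$.

For $y\in\rL^2(M)$, let $\rk(y)$ be the trace of the support projection of $|y|$. The rank is subadditive, is invariant under adjoints, and does not increase under left or right multiplication by elements of $M$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-rank}
\|y\|_1\leq\rk(y)^{1/2}\|y\|_2.
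\end{equation}
To {\em cut $y$ at height} $\rho>0$ means to write $y=y'+y''$ with $y'=y\mathbf 1_{[0,\rho]}(|y|)$. Then
\begin{equation}\label{eq-cut}
\|y'\|_\infty\leq\rho,\quad\|y'\|_2^2\leq\rho\|y\|_1,\quad\rk(y'')\leq\|y\|_1/\rho,\quad\|y'\|_1+\|y''\|_1=\|y\|_1.
\end{equation}

\subsection{Coefficients of tempered representations}\label{subsection-coefficients}
A function $\psi$ on $\Gamma$ defines a functional on $\C\Gamma$ by $\widehat\psi(x)=\sum_g\psi(g)x(g^{-1})$. We have $\psi\in\sB$ exactly when $\widehat\psi$ is bounded for the norm of $A$, and then $\|\psi\|_\sB=\|\widehat\psi\|$. We extend $\widehat\psi$, and all tempered representations, normally to $A^{**}$. When no confusion can arise, we write $x\xi$ for the action of $x\in A^{**}$ on a vector $\xi$.

Every element of $\sB$ has the form $[\xi,\eta]$ for some tempered representation. The associated functional is $x\mapsto\langle x\xi,\eta\rangle$, and
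$$a[\xi,\eta]b=[a\xi,b^*\eta],\qquad[\xi,\eta]^*=[\eta,\xi]\qquad(a,b\in\C\Gamma).$$
Also, $(L_fy)^*=R_f(y^*)$, so that $\Delta_f(\xi,\eta)^*=\Delta'_f(\eta,\xi)$.

For $y\in\ell^2(\Gamma)$ we have $\widehat y(x)=\tau(yx)$ and $\|y\|_\sB=\|y\|_1$. Let $z_{\rm s}\in A^{**}$ be the central projection for which $z_{\rm s}A^{**}$ is the kernel of $A^{**}\to M$. The closure of $\ell^2(\Gamma)$ in $\sB$ is $\rL^1(M)$, the space of functionals vanishing on $z_{\rm s}A^{**}$.

The support of a pure state of $A$ is a minimal projection $p\in A^{**}$. Since $M$ is diffuse, $p\leq z_{\rm s}$. Thus $\widehat y(p)=0$ for every $y\in\ell^2(\Gamma)$.

\subsection{Hyperbolic groups}
We refer to \cite[Chapter III.H]{BH99} for the geometry. Fix $\delta\geq0$ such that $(g|k)\geq\min\{(g|h),(h|k)\}-\delta$ for all $g,h,k\in\Gamma$. Put $S_n=\{g\in\Gamma:|g|=n\}$.

The space $\sH$ is invariant under left translations, and its restriction to $\partial\Gamma$ is dense in $\rC(\partial\Gamma,\R)$. Indeed, every $g\in\Gamma$ lies within uniformly bounded distance of a geodesic ray from $e$ to some $\omega_g\in\partial\Gamma$. A real function on $\partial\Gamma$ that is Lipschitz for a visual metric therefore extends to an element of $\sH$ by $f(g)=f(\omega_g)$.

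The definition of the Gromov product gives
\begin{equation}\label{eq-gromov}
(gk|g)+(k|g^{-1})=|g|\qquad(g,k\in\Gamma).
\end{equation}
Consequently, every $f\in\sH$ satisfies
\begin{equation}\label{eq-pingpong}
|f(gk)-f(g)|\,|f(k)-f(g^{-1})|\leq C\exp(-\alpha|g|)\qquad(g,k\in\Gamma).
\end{equation}
In a free group this reflects the rule that, for $g\neq e$, either $k$ begins like $g^{-1}$ or $gk$ begins like $g$.

We use two analytic results about hyperbolic groups. For free groups, both are due to Haagerup \cite{Ha79}.

\begin{thm}\label{thm-input}
There are constants $C,C_0,d>0$ such that the following hold.
\begin{itemize}
\item[$(\rm i)$] {\rm(Jolissaint \cite{Jo90}, de la Harpe \cite{dlH88})} If $x$ is supported on $S_n$, then $\|x\|_\infty\leq C(1+n)^d\|x\|_2$.
\item[$(\rm ii)$] {\rm(Ozawa \cite[Theorem 1]{Oz08})} For $0<r<1$, the multiplier $(m_ry)(g)=r^{|g|}y(g)$ has norm at most $C_0$ on $A$.
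\end{itemize}
\end{thm}

Let $\sT$ be the space of functions $y$ on $\Gamma$ with $\sup_n\|y|_{S_n}\|_2<\infty$. It is a $\C\Gamma$-bimodule containing $\ell^2(\Gamma)$.

\begin{lem}\label{lem-multipliers}
Let $\psi\in\sB$, $f\in\sH$ and $a,b\in\C\Gamma$.
\begin{itemize}
\item[$(\rm i)$] If $|y(g)|\leq\exp(-\alpha|g|)|\psi(g)|$ for all $g$, then $y\in M$ and $\|y\|_\infty\leq C\|\psi\|_\sB$.
\item[$(\rm ii)$] We have $\|L_f(\psi b)-(L_f\psi)b\|_2\leq C_b\|\psi\|_\sB$, where $C_b$ depends only on $f$ and $b$.
\item[$(\rm iii)$] For $0<r<1$, we have $m_r\psi\in\ell^2(\Gamma)$ and $\|m_r\psi\|_1\leq C_0\|\psi\|_\sB$.
\item[$(\rm iv)$] If $y\in\sT$, then $\|m_r(ayb)-a(m_ry)b\|_2\to0$ as $r\to1$.
\end{itemize}
\end{lem}

\begin{proof}
By duality, Theorem \ref{thm-input}$(\rm i)$ gives $\|\psi|_{S_n}\|_2\leq C(1+n)^d\|\psi\|_\sB$. Together with Theorem \ref{thm-input}$(\rm ii)$, this proves $(\rm iii)$. In $(\rm i)$ we get $\|y|_{S_n}\|_\infty\leq C(1+n)^{2d}\exp(-\alpha n)\|\psi\|_\sB$, and we sum over $n$.

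For $(\rm ii)$ and $(\rm iv)$ we may assume that $a,b\in\Gamma$. Since $(gb|g)\geq|g|-|b|$, we have $|f(gb)-f(g)|\leq C_b\exp(-\alpha|g|)$, and $(\rm ii)$ follows from $(\rm i)$. For $r\geq\frac12$ we have $|r^{|agb|}-r^{|g|}|\leq C_{a,b}(1-r)r^{|g|}$. Since $\sum_n(1-r)^2r^{2n}\leq1-r$, this gives $(\rm iv)$.
\end{proof}

\subsection{Boundary representations}\label{subsection-boundary}
Let $(\pi,H)$ be an irreducible tempered representation. Any isometric intertwiner $\iota$ from $H$ into a boundary representation becomes a realization after we restrict to the invariant subspace generated by $\iota H$. In particular, realizations exist: extend a vector state of $\pi$ from $A$ to $\rC(\partial\Gamma)\rtimes\Gamma$ and take the GNS representation.

To a realization we attach the map $\Phi(f)=\iota^*P(f)\iota$ on $\rC(\partial\Gamma)$. Two realizations $\iota_1,\iota_2$ are equivalent if and only if they have the same map $\Phi$. In that case, $P_1(f)\iota_1\zeta\mapsto P_2(f)\iota_2\zeta$ extends to the required unitary.

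\begin{lem}\label{lem-unique}
Suppose that $\pi$ has only one realization $\iota:H\to K$. Then $K$ is an irreducible boundary representation and contains $\pi$ with multiplicity one.
\end{lem}

\begin{proof}
Let $q$ be a nonzero projection commuting with $\sigma$ and $P$. By Schur's lemma, $\iota^*q\iota=s1$ for a scalar $s$, and $s>0$ because $\iota H$ is cyclic. The isometry $s^{-1/2}q\iota$ has the same map $\Phi$ as $\iota$. Thus $\iota^*P(f)(q-s)\iota=0$ for all $f$. Cyclicity gives $q=s1$, so $q=1$.

Any other isometric intertwiner $\iota':H\to K$ is now a realization. Hence $\iota'=U\iota$ for a unitary $U$ commuting with $\sigma$ and $P$, and such a unitary is scalar.
\end{proof}

The next lemma rests on the counting argument behind Haagerup's inequality. Bounds of this kind on spheres also play a central role in \cite{KS01,HKS22}.

\begin{lem}\label{lem-spheres}
Let $(\sigma,P,K)$ be a boundary representation, $\xi,\eta\in K$ and $f,f'\in\sH$. Then $\Delta_f(\xi,\eta)$ and $\Delta'_f(\xi,\eta)$ belong to $\sT$, and
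\begin{equation}\label{eq-boundary-identity}
[P(f)\xi,P(f')\eta]-L_f[\xi,P(f')\eta]-R_{f'}[P(f)\xi,\eta]+L_fR_{f'}[\xi,\eta]\in\ell^2(\Gamma).
\end{equation}
\end{lem}

\begin{proof}
We also write $P$ for the spectral measure on $\partial\Gamma$. For $\omega\in\partial\Gamma$, put $(\omega|g)=\liminf_{k\to\omega}(k|g)$. The corresponding upper limit is larger by at most $\delta$. For $g\in S_n$, the Borel sets
$$Z_j(g)=\{\omega\in\partial\Gamma:j\leq(\omega|g)<j+1\},\qquad0\leq j\leq n,$$
partition $\partial\Gamma$. By \eqref{eq-gromov}, every $\omega'\in g^{-1}Z_j(g)$ satisfies $(\omega'|g^{-1})\geq n-j-1-\delta$.

Fix $n,j,\omega,\omega'$. We claim that at most $C$ elements $g\in S_n$ satisfy both $\omega\in Z_j(g)$ and $\omega'\in g^{-1}Z_j(g)$. If $g$ and $h$ do, then $(g|h)\geq j-\delta$ and $(g^{-1}|h^{-1})\geq n-j-1-2\delta$. Write $g=g_1g_2$ and $h=h_1h_2$ with $|g_1|=|h_1|=j$ and $|g_2|=|h_2|=n-j$. Hyperbolicity gives $|g_1^{-1}h_1|\leq6\delta$ and $|g_2h_2^{-1}|\leq2+8\delta$. This proves the claim.

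Set $c_j(g)=\|P(Z_j(g))\xi\|\,\|P(g^{-1}Z_j(g))\eta\|$. Integrating the claim against the product of the spectral measures of $\xi$ and $\eta$, we obtain
\begin{equation}\label{eq-count}
\sum_{g\in S_n}c_j(g)^2\leq C\|\xi\|^2\|\eta\|^2.
\end{equation}
We have $|f-f(g)|\leq C\exp(-\alpha j)$ on $Z_j(g)$. By covariance,
$$|\Delta_f(\xi,\eta)(g)|=|\langle(P(f)-f(g))\xi,\sigma(g)\eta\rangle|\leq C\sum_{j=0}^n\exp(-\alpha j)c_j(g).$$
Together with \eqref{eq-count}, this shows that $\Delta_f(\xi,\eta)\in\sT$. Taking adjoints gives the assertion for $\Delta'_f$.

We also have $|f'-f'(g^{-1})|\leq C\exp(-\alpha(n-j))$ on $g^{-1}Z_j(g)$. The value at $g\in S_n$ of the function in \eqref{eq-boundary-identity} is
$$\langle(P(f)-f(g))\xi,\sigma(g)(P(f')-f'(g^{-1}))\eta\rangle,$$
which has modulus at most $C\exp(-\alpha n)\sum_jc_j(g)$. Its $\ell^2$-norm on $S_n$ is therefore at most $C(n+1)\exp(-\alpha n)\|\xi\|\|\eta\|$.
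\end{proof}

\section{Proof of Theorem \ref{thm-riesz}}

\subsection{An endpoint estimate}
The following proposition takes the place that the Mei--Ricard theorem has in \cite{HI23}. Its first two inequalities express weak type $(1,1)$. The third is a cancellation property. Its classical counterpart is the good behavior of truncated integrals of conjugate functions (see \cite{Al81}).

\begin{prop}\label{prop-endpoint}
Let $f\in\sH$ and $t,\rho>0$, and let $h\in\rL^2(M)$ satisfy $\|h\|_1\leq t$. Then $L_fh=G+B$, where $G,B\in\rL^2(M)$ satisfy
$$\|G\|_2^2\leq C\rho t,\qquad\rk(B)\leq Ct/\rho,\qquad|\tau(Bx)|\leq Ct+C_x\,t\sqrt{t/\rho}$$
for every $x\in\C\Gamma$ with $\|x\|_\infty\leq1$. Here $C$ depends only on $f$, and $C_x$ only on $f$ and $x$. The same statement holds for $R_f$.
\end{prop}

\begin{proof}
The assertion for $R_f$ follows from the one for $L_f$ by taking adjoints. We may assume that $|f|\leq1$. Write $F$ for the self-adjoint contraction $L_f$ on $\rL^2(M)$.

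In the first three steps we suppose that $h=\xi\xi^*$, with $\xi\in\C\Gamma$ and $\|\xi\|_2^2\leq t$. Put
$$\eta=F\xi,\qquad u_0=F(\xi\xi^*),\qquad u_1=F(\xi\eta^*),\qquad v=L_fR_fh.$$
These elements belong to $\C\Gamma$, and $\|\eta\|_2^2\leq t$.

\smallskip
{\bf Step 1: a weighted identity.} Let $\C\Gamma$ act on $\rL^2(M)$ by left multiplication. As operators,
$$FhF-u_0F-Fu_0^*+v=\sum_gh(g)\,(F-f(g))\,g\,(F-f(g^{-1})).$$
By \eqref{eq-pingpong}, the matrix entries of the right side are dominated in modulus by those of convolution with $g\mapsto C\exp(-\alpha|g|)|h(g)|$. By Lemma \ref{lem-multipliers}$(\rm i)$, this operator has norm at most $Ct$.

Next, the coefficient at $g$ of $\eta\eta^*-u_1-u_1^*+v$ is
$$\sum_k(f(gk)-f(g))(f(k)-f(g^{-1}))\,\xi(gk)\overline{\xi(k)}.$$
The function $g\mapsto\sum_k|\xi(gk)||\xi(k)|$ has norm at most $t$ in $\sB$. Hence \eqref{eq-pingpong} and Lemma \ref{lem-multipliers}$(\rm i)$ give $\|\eta\eta^*-u_1-u_1^*+v\|_\infty\leq Ct$. This is the Cotlar identity of \cite{MR17}, with a bounded error.

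We eliminate $v$ between the two estimates. For every $w\in M$ we obtain
\begin{equation}\label{eq-weighted}
\|\xi^*(Fw)\|_2^2\leq2\re\langle Fw,u_0^*w\rangle-2\re\langle w,u_1^*w\rangle+\|\eta^*w\|_2^2+Ct\|w\|_2^2.
\end{equation}
On the other hand, $\langle u_0,w\rangle=\langle\xi^*,\xi^*(Fw)\rangle$ and $\langle u_1,w\rangle=\langle\eta^*,\xi^*(Fw)\rangle$. Thus
\begin{equation}\label{eq-testing}
|\langle u_i,w\rangle|^2\leq t\,\|\xi^*(Fw)\|_2^2\qquad(i=0,1).
\end{equation}

\smallskip
{\bf Step 2: the weak type bound.} Set
$$S=u_0u_0^*+u_1u_1^*,\qquad\mu=\tau\big(S(\rho^2+S)^{-1}\big),\qquad w_i=(\rho^2+S)^{-1}u_i.$$
Then $\mu=\langle u_0,w_0\rangle+\langle u_1,w_1\rangle$. Since $w_iw_i^*\leq S(\rho^2+S)^{-2}$, we have
$$\|w_i\|_\infty\leq1/\rho,\qquad\|w_i\|_2^2\leq\mu/\rho^2,\qquad\|u_j^*w_i\|_2^2\leq\mu\qquad(i,j=0,1).$$
Applying \eqref{eq-weighted} and \eqref{eq-testing} to $w_0$ and $w_1$, we find
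$$\mu^2\leq4t\left(\frac{4\mu}{\rho}+\frac{Ct}{\rho^2}\right).$$
It follows that $\mu\leq Ct/\rho$. The projection $q=\mathbf 1_{(\rho^2,\infty)}(S)$ satisfies
\begin{equation}\label{eq-weak}
\tau(q)\leq2\mu\quad\text{and}\quad\|q^\perp u_0\|_2^2\leq\tau(Sq^\perp)\leq2\rho^2\mu.
\end{equation}
So $G=q^\perp u_0$ and $B=qu_0$ satisfy the first two required inequalities.

\smallskip
{\bf Step 3: cancellation.} Let $\beta=\max_i|\tau(q^\perp u_i)|$. Since $F(q^\perp)=f(e)1-F(q)$, the bounds \eqref{eq-weak} give
$$|\langle F(q^\perp),u_0^*q^\perp\rangle|\leq\beta+\|q\|_2\|q^\perp u_0\|_2\leq\beta+2\rho\mu\leq\beta+Ct.$$
Moreover, $|\langle q^\perp,u_1^*q^\perp\rangle|\leq\beta$. Taking $w=q^\perp$ in \eqref{eq-weighted} and \eqref{eq-testing}, we get $\beta^2\leq t(4\beta+Ct)$, and so $\beta\leq Ct$. As $|\tau(u_0)|=|f(e)|\|\xi\|_2^2\leq t$, we conclude that $|\tau(B)|\leq Ct$.

\smallskip
{\bf Step 4: the general case.} An arbitrary $h$ as in the statement can be written as $\sum_{k=0}^3{\rm i}^kh_k$, where the $h_k\in\rL^2(M)$ are positive and $\|h_k\|_1\leq t$. Approximate $h_k^{1/2}$ in $\rL^4(M)$ by $\xi_k\in\C\Gamma$. We can arrange that $\|\xi_k\|_2^2\leq2t$ and $\|h_k-\xi_k\xi_k^*\|_2^2\leq\rho t$. Apply the preceding steps to each $\xi_k\xi_k^*$ and include the approximation errors in $G$. This gives $L_fh=G+B$ with
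\begin{equation}\label{eq-basic-decomposition}
\|G\|_2^2\leq C\rho t,\qquad\rk(B)\leq Ct/\rho,\qquad|\tau(B)|\leq Ct.
\end{equation}

Finally, let $x\in\C\Gamma$ be a contraction. Since $\|hx\|_1\leq t$, we also have a decomposition $L_f(hx)=G'+B'$ satisfying \eqref{eq-basic-decomposition}. The element
$$Bx-B'=G'-Gx+\big((L_fh)x-L_f(hx)\big)$$
has rank at most $Ct/\rho$. By Lemma \ref{lem-multipliers}$(\rm ii)$, its $\rL^2$-norm is at most $C\sqrt{\rho t}+C_xt$. After enlarging $C_x$, \eqref{eq-rank} gives $\|Bx-B'\|_1\leq Ct+C_xt\sqrt{t/\rho}$. Since $|\tau(B')|\leq Ct$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm-riesz}}
We decompose $m_r\psi$ in two ways and compare the results. The first decomposition comes from Proposition \ref{prop-endpoint}. The second expresses that a singular functional concentrates on projections of small trace.

\begin{proof}[Proof of Theorem \ref{thm-riesz}]
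Write $\psi=\psi_{\rm n}+\psi_{\rm s}$, where $\psi_{\rm n}\in\rL^1(M)$ and $\psi_{\rm s}$ is supported on $z_{\rm s}$. After subtracting an element of $\ell^2(\Gamma)$ from $\psi$, we may assume that $\|\psi_{\rm n}\|_\sB\leq\varepsilon$. We will show that $\|\psi\|_\sB\leq C\varepsilon$.

Put $y_0=\psi-\sum_{k=1}^Na_ky_kb_k\in\ell^2(\Gamma)$. By Lemma \ref{lem-spheres}, all the $y_k$ belong to $\sT$, and hence so does $\psi$. Fix a contraction $x\in\C\Gamma$.

By Lemma \ref{lem-multipliers}$(\rm iii)$, for $1\leq k\leq N$ the function $m_ry_k$ has the form $h'-L_{f_k}h$ or $h'-R_{f_k}h$, where $h,h'\in\rL^2(M)$ have $\rL^1$-norm at most $C\varepsilon$. Cut $h'$ at height $\rho$ and apply Proposition \ref{prop-endpoint} to $h$. For all sufficiently large $\rho$, and uniformly in $r$, we get $m_ry_k=G_k+B_k$ with
$$\|G_k\|_2^2\leq C\rho\varepsilon,\qquad\rk(B_k)\leq C\varepsilon/\rho,\qquad|\tau(B_kb_kxa_k)|\leq C\varepsilon.$$
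Fix such a $\rho$, also requiring that $\rho\geq\varepsilon$ and $\rho\varepsilon\geq(\|y_0\|_2+1)^2$. Set $B=\sum_ka_kB_kb_k$ and $G=m_r\psi-B$. By Lemma \ref{lem-multipliers}$(\rm iv)$, the difference between $G$ and $m_ry_0+\sum_ka_kG_kb_k$ tends to zero in $\rL^2(M)$ as $r\to1$. So for $r$ close to $1$,
\begin{equation}\label{eq-first}
m_r\psi=G+B,\qquad\|G\|_2^2\leq C\rho\varepsilon,\qquad\rk(B)\leq C\varepsilon/\rho,\qquad|\tau(Bx)|\leq C\varepsilon.
\end{equation}

For the second decomposition, put $D=1+C_0\|\psi\|_\sB$. By Kaplansky's density theorem, there is a net of contractions in $\C\Gamma$ converging strongly to $z_{\rm s}$ in the universal representation of $A$. Along this net, $a\psi\to\psi_{\rm s}$ in $\sB$ and $\|a\|_2\to0$. We can therefore fix a contraction $a\in\C\Gamma$ with
$$\|\psi-a\psi\|_\sB\leq2\varepsilon\quad\text{and}\quad\|a\|_2\leq\frac{\varepsilon^2}{D\rho}.$$
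Consider the three terms of
$$m_r\psi=m_r(\psi-a\psi)+a(m_r\psi)+\big(m_r(a\psi)-a(m_r\psi)\big).$$
The first has $\rL^1$-norm at most $C\varepsilon$; we cut it at height $\rho$. For the second, note that $\|m_r\psi\|_1\leq D$, and cut $m_r\psi=y'+y''$ at height $D\rho/\varepsilon$. Then $\|ay'\|_2\leq\varepsilon$ and $\rk(ay'')\leq\varepsilon/\rho$. The third term tends to zero in $\rL^2(M)$, because $\psi\in\sT$. By \eqref{eq-cut}, for $r$ close to $1$ we obtain
\begin{equation}\label{eq-second}
m_r\psi=G'+B',\qquad\|G'\|_2^2\leq C\rho\varepsilon,\qquad\rk(B')\leq C\varepsilon/\rho,\qquad\|G'\|_1\leq C\varepsilon.
\end{equation}

By \eqref{eq-first} and \eqref{eq-second}, the element $G-G'=B'-B$ has $\rL^2$-norm at most $C\sqrt{\rho\varepsilon}$ and rank at most $C\varepsilon/\rho$. Hence $\|G-G'\|_1\leq C\varepsilon$ by \eqref{eq-rank}, and
$$|\tau((m_r\psi)x)|\leq|\tau(Bx)|+\|G-G'\|_1+\|G'\|_1\leq C\varepsilon.$$
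Letting $r\to1$ gives $|\widehat\psi(x)|\leq C\varepsilon$. The constant does not depend on $x$, so $\|\psi\|_\sB\leq C\varepsilon$.
\end{proof}

\section{Proofs of Theorems \ref{thm-main}, \ref{thm-states}, \ref{thm-restriction}}

\subsection{Localization at a pure state}\label{subsection-localization}
Fix an irreducible tempered representation $(\pi,H)$, a unit vector $v\in H$, and a boundary representation $(\sigma,P,K)$ containing $\pi$. Let $p\in A^{**}$ be the support of the pure state $\langle\pi(\,\cdot\,)v,v\rangle$, and let $z$ be the central support of $p$.

The subspace $zK$ is the $\pi$-isotypic component of $K$. We identify it with $H\otimes E$ for a Hilbert space $E$, so that $\Gamma$ acts on it by $\pi\otimes1$. Then $pK=v\otimes E$, which we identify with $E$. Every $T\in\sigma(\Gamma)'$ commutes with $z$ and acts on $zK$ as $1\otimes T_0$ for some $T_0\in\mathbf B(E)$. Every $T_0$ occurs in this way.

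The functional $\psi\mapsto\widehat\psi(p)$ is analogous to the mass that a measure gives to a point. We first extend it to the functions $L_f\psi$ and $R_f\psi$, which need not belong to $\sB$.

\begin{lem}\label{lem-mass}
There is a linear functional $\Lambda$ on the space of all complex functions on $\Gamma$ such that:
\begin{itemize}
\item[$(\rm i)$] $\Lambda(\psi)=\widehat\psi(p)$ for $\psi\in\sB$; in particular, $\Lambda$ vanishes on $\ell^2(\Gamma)$.
\item[$(\rm ii)$] $\Lambda(y^*)=\overline{\Lambda(y)}$ for all $y$.
\item[$(\rm iii)$] $\Lambda(L_f[\xi,\eta])=0$ whenever $f\in\sH$, $\xi,\eta\in K$ and $p\eta=0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathscr N$ be the linear span of $\ell^2(\Gamma)$, the functions $\Delta_f(\xi,\eta)$ with $p\eta=0$, and the functions $\Delta'_f(\xi,\eta)$ with $p\xi=0$. We claim that $\widehat\psi(p)=0$ for every $\psi\in\sB\cap\mathscr N$.

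Write $\equiv$ for equality modulo $\ell^2(\Gamma)$, and fix a finite expression
$$\psi\equiv\sum_k\Delta_{f_k}(\xi_k,\eta_k)+\sum_l\Delta'_{f'_l}(\xi'_l,\eta'_l),\qquad p\eta_k=p\xi'_l=0.$$
For a self-adjoint contraction $c\in\C\Gamma$, Lemma \ref{lem-multipliers}$(\rm ii)$ and its adjoint give
$$c\psi c\equiv\sum_kc\,\Delta_{f_k}(\xi_k,c\eta_k)+\sum_l\Delta'_{f'_l}(c\xi'_l,\eta'_l)\,c.$$
Evaluation at $p$ is contractive on $\sB$ and vanishes on $\ell^2(\Gamma)$. So Theorem \ref{thm-riesz} yields
$$|\widehat\psi(cpc)|\leq C\Big(\sum_k\|\xi_k\|\|c\eta_k\|+\sum_l\|c\xi'_l\|\|\eta'_l\|\Big),$$
with $C$ independent of $c$. By Kaplansky's density theorem, we can let $c$ tend strongly to $p$ in the universal representation. The right side tends to $0$ and the left side to $|\widehat\psi(p)|$. This proves the claim.

Thus $\psi\mapsto\widehat\psi(p)$ extends to a linear functional on $\sB+\mathscr N$ that vanishes on $\mathscr N$. Extend it algebraically to a functional $\Lambda_0$ on all functions, and put $\Lambda(y)=\frac12(\Lambda_0(y)+\overline{\Lambda_0(y^*)})$. Then $(\rm i)$ and $(\rm ii)$ hold. Moreover, $\Lambda$ vanishes on $\mathscr N$, because $\mathscr N^*=\mathscr N$. If $p\eta=0$, then
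$$\Lambda(L_f[\xi,\eta])=\langle pP(f)\xi,\eta\rangle-\Lambda(\Delta_f(\xi,\eta))=0,$$
which is $(\rm iii)$.
\end{proof}

No continuity of $\Lambda$ is asserted or needed. Accordingly, we work on the subspace $K_0=(H\odot E)\oplus(1-z)K$, where $\odot$ is the algebraic tensor product. This subspace is invariant under $\sigma(\Gamma)'$.

For $f\in\sH$, define a linear functional on $H$ by $\ell_f(\zeta)=\Lambda(L_f[\zeta,v])$. Let $\kappa_f:K_0\to E$ be the linear map that vanishes on $(1-z)K$ and satisfies $\kappa_f(\zeta\otimes m)=\ell_f(\zeta)m$. Finally, define
$$\theta_f:K_0\to E,\qquad\theta_f(\xi)=pP(f)\xi-\kappa_f(\xi).$$

\begin{prop}\label{prop-commutant}
For all $f,f'\in\sH$, $\xi,\eta\in K_0$ and $T\in\sigma(\Gamma)'$,
\begin{equation}\label{eq-key}
\langle\theta_f(T\xi),\theta_{f'}(\eta)\rangle=\langle\theta_f(\xi),\theta_{f'}(T^*\eta)\rangle.
\end{equation}
\end{prop}

\begin{proof}
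Let $\xi\in K_0$ and $\eta\in K$. Write $z\xi=\sum_j\zeta_j\otimes m_j$, a finite sum, and $p\eta=v\otimes m$. Then $[\xi,p\eta]=\sum_j\langle m_j,m\rangle[\zeta_j,v]$. By Lemma \ref{lem-mass}$(\rm iii)$,
$$\Lambda(L_f[\xi,\eta])=\Lambda(L_f[\xi,p\eta])=\langle\kappa_f(\xi),p\eta\rangle.$$
Taking adjoints gives $\Lambda(R_{f'}[\xi,\eta])=\langle p\xi,\kappa_{f'}(\eta)\rangle$ for $\xi\in K$ and $\eta\in K_0$.

Now let $\xi,\eta\in K_0$ and apply $\Lambda$ to \eqref{eq-boundary-identity}. We obtain
\begin{align*}
-\Lambda(L_fR_{f'}[\xi,\eta])&=\langle pP(f)\xi,pP(f')\eta\rangle-\langle\kappa_f(\xi),pP(f')\eta\rangle-\langle pP(f)\xi,\kappa_{f'}(\eta)\rangle\\
&=\langle\theta_f(\xi),\theta_{f'}(\eta)\rangle-\langle\kappa_f(\xi),\kappa_{f'}(\eta)\rangle.
\end{align*}
We have $[T\xi,\eta]=[\xi,T^*\eta]$, $\kappa_f(T\xi)=T_0\kappa_f(\xi)$ and $\kappa_{f'}(T^*\eta)=T_0^*\kappa_{f'}(\eta)$. Comparing the last display for the pairs $(T\xi,\eta)$ and $(\xi,T^*\eta)$ proves \eqref{eq-key}.
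\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
The theorem follows from two lemmas, one for each alternative other than monotony.

\begin{lem}\label{lem-duplicity}
If an irreducible tempered representation $(\pi,H)$ has two inequivalent realizations, then it satisfies alternative $(\rm ii)$ of Theorem \ref{thm-main}. Moreover, $K_+$ and $K_-$ are inequivalent, and they are the only irreducible boundary representations containing $\pi$.
\end{lem}

\begin{proof}
Let $K$ be the direct sum of a set of representatives of all the realizations of $\pi$. Two of them have distinct maps $\Phi_1,\Phi_2$. Choose $f_0\in\sH$ and a unit vector $v\in H$ with
\begin{equation}\label{eq-distinct}
\langle\Phi_1(f_0)v,v\rangle\neq\langle\Phi_2(f_0)v,v\rangle.
\end{equation}
We apply Section \ref{subsection-localization} to this $K$ and this $v$. Each realization is then given by $\zeta\mapsto\zeta\otimes m$ for a unit vector $m\in E$.

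For $f\in\sH$ and $\zeta\in H$, define bounded operators on $E$ by
$$Y_f(\zeta)m=pP(f)(\zeta\otimes m),\qquad X_f(\zeta)=Y_f(\zeta)-\ell_f(\zeta)1.$$
Thus $\theta_f(\zeta\otimes m)=X_f(\zeta)m$. By \eqref{eq-key}, the operator $X_{f'}(\zeta')^*X_f(\zeta)$ commutes with every $T_0\in\mathbf B(E)$. Therefore
\begin{equation}\label{eq-scalar}
X_{f'}(\zeta')^*X_f(\zeta)\in\C1\qquad(f,f'\in\sH,\ \zeta,\zeta'\in H).
\end{equation}

The operator $Y=Y_{f_0}(v)$ is self-adjoint, and it is not scalar by \eqref{eq-distinct}. Put $X=Y-\ell_{f_0}(v)1$. Since $X^*X$ is scalar, the spectrum of $Y$ lies on a circle centered at $\ell_{f_0}(v)$. It also lies on the real line, so it consists of exactly two points, and the circle has positive radius. Let $q_+,q_-$ be the two spectral projections of $Y$, and put $\mathscr D=\C q_++\C q_-$. Then $X$ is an invertible element of $\mathscr D$. By \eqref{eq-scalar},
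\begin{equation}\label{eq-slices}
Y_f(\zeta)\in\mathscr D\qquad(f\in\sH,\ \zeta\in H).
\end{equation}
Next apply \eqref{eq-key} with $T=z$, $\xi\in(1-z)K$, $f'=f_0$ and $\eta=v\otimes m$. It gives $\langle pP(f)\xi,Xm\rangle=0$ for every $m\in E$. Hence
\begin{equation}\label{eq-offdiagonal}
pP(f)(1-z)=0\qquad(f\in\sH).
\end{equation}

The space $\sH$ is translation invariant, and $\pi(\Gamma)v$ is total in $H$. By covariance, \eqref{eq-offdiagonal} therefore implies that $zK$ is invariant under $P$. In the same way, \eqref{eq-slices} implies that $P(f)|_{zK}\in\mathbf B(H)\otimes\mathscr D$. We conclude that
$$P(f)|_{zK}=\Phi_+(f)\otimes q_++\Phi_-(f)\otimes q_-\qquad(f\in\rC(\partial\Gamma)),$$
where $\Phi_\pm$ are unital $*$-representations covariant for $\pi$. They define perfect realizations $K_\pm=(\pi,\Phi_\pm,H)$, with $\iota_\pm$ the identity map. These are distinct, because the numbers $\langle\Phi_\pm(f_0)v,v\rangle$ are the two eigenvalues of $Y$. Since $\pi$ is irreducible, $K_+$ and $K_-$ are irreducible and inequivalent as boundary representations.

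The realization given by $m\in E$ has map $s\Phi_++(1-s)\Phi_-$, where $s=\|q_+m\|^2$. For $0<s<1$, this is the map of $\sqrt s\,\iota_+\oplus\sqrt{1-s}\,\iota_-$. The range of this isometry generates $K_+\oplus K_-$, whose only nontrivial invariant subspaces are the two summands. These realizations are therefore neither perfect nor irreducible, and the lemma follows.
\end{proof}

\begin{lem}\label{lem-oddity}
Suppose that an irreducible tempered representation $(\pi,H)$ has only one realization $H\subset K$, and that $H\neq K$. Then there is an irreducible $\Gamma$-invariant subspace $H'\subset K\ominus H$ such that $P(\rC(\partial\Gamma))H\subset H\oplus H'$.
\end{lem}

\begin{proof}
Apply Section \ref{subsection-localization} with any unit vector $v\in H$. By Lemma \ref{lem-unique}, we have $E=\C$ and $zK=H$. Put $w_f=(1-z)P(f)v$ for $f\in\sH$. Then $\theta_f(\xi)=\langle\xi,w_f\rangle$ for $\xi\in K\ominus H$. By covariance and the cyclicity of $v$, the closed span $H'$ of the vectors $\sigma(g)w_f$ contains $(1-z)P(\rC(\partial\Gamma))H$. Since $H\neq K$, some $w_{f_0}$ is nonzero.

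Let $T\in\sigma(\Gamma)'$. For $\xi,\eta\in K\ominus H$, equation \eqref{eq-key} reads
$$\langle T\xi,w_{f_0}\rangle\langle w_f,\eta\rangle=\langle\xi,w_{f_0}\rangle\langle Tw_f,\eta\rangle.$$
Taking $\xi=w_{f_0}$, we find that $Tw_f=cw_f$, where $c=\langle Tw_{f_0},w_{f_0}\rangle/\|w_{f_0}\|^2$ does not depend on $f$. Thus every element of $\sigma(\Gamma)'$ is scalar on $H'$, and $H'$ is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The three alternatives exclude one another. A realization exists by Section \ref{subsection-boundary}. If it is unique, then $(\rm i)$ or $(\rm iii)$ holds. Otherwise $(\rm ii)$ holds by Lemma \ref{lem-duplicity}.

Assume $(\rm iii)$, identify $H$ with $\iota H$, and take $H'$ as in Lemma \ref{lem-oddity}. Let $\pi'$ be the representation of $\Gamma$ on $H'$. By Lemma \ref{lem-unique}, $K$ is an irreducible boundary representation and $\pi'$ is inequivalent to $\pi$. The realization $H'\subset K$ of $\pi'$ is irreducible and not perfect. By Lemma \ref{lem-duplicity}, it is the only realization of $\pi'$. So $\pi'$ is odd.

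Applying Lemma \ref{lem-oddity} to $\pi'$, we get an irreducible $\Gamma$-invariant subspace $H''\perp H'$ with $P(\rC(\partial\Gamma))H'\subset H'\oplus H''$. Some operator $P(f)$ has a nonzero matrix coefficient between $H'$ and $H$, so $H''$ is not orthogonal to $H$. Thus $H''$ is a copy of $\pi$, and $H''=H$ by multiplicity one. It follows that $H\oplus H'$ is invariant under $P$, and hence equals $K$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm-states} and \ref{thm-restriction}}

\begin{proof}[Proof of Theorem \ref{thm-states}]
Let $(\pi,H,v)$ be the GNS triple of a pure state of $A$. A realization of $\pi$ with map $\Phi$ gives the state extension
$$fg\mapsto\langle\Phi(f)\pi(g)v,v\rangle\qquad(f\in\rC(\partial\Gamma),\ g\in\Gamma).$$
Every state extension arises in this way from its own GNS representation. By Theorem \ref{thm-main}, the set of extensions is a point or a segment. It is also a face of the state space of $\rC(\partial\Gamma)\rtimes\Gamma$, so its extreme points are exactly the pure extensions.
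\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-restriction}]
Let $\pi$ be an irreducible subrepresentation of $\sigma$. Then $\pi$ is tempered, and its inclusion in $K$ is a realization. If $\pi$ is monotonous or odd, this realization is unique, so $K$ is determined by $\pi$. By Theorem \ref{thm-main}, $\sigma$ is then $\pi$ or a sum of two inequivalent irreducible representations. If $\pi$ is duplicitous, Lemma \ref{lem-duplicity} shows that $K$ is $K_+$ or $K_-$, and in both cases $\sigma\cong\pi$.
\end{proof}

\end{document}
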